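# Parallel Glauber dynamics under a spectral condition, and RNC sampling of spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample from the high-temperature Ising mixed $p$-spin model, to total variation error $\varepsilon$, in depth $\operatorname{polylog}(n/\varepsilon)$ and with work almost linear in the input. The best previous depth was $\widetilde O(n^{1/3})$. This follows from a simulation theorem that holds at every temperature: if the signed interactions are bounded in operator norm, then $n$ steps of Glauber dynamics can be generated in polylogarithmic depth from any starting state.

## 1. Introduction

The mixed $p$-spin model is the measure $\mu(x)\propto e^{H(x)}$ on $\{\pm1\}^n$, where
$$H(x)=h\cdot x+\sum_{p=2}^{p_*}\frac{\beta_p}{n^{(p-1)/2}}\sum_{i_1,\dots,i_p\text{ distinct}}G_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p}. \tag{1}$$
The $G_{i_1\dots i_p}$ are independent standard Gaussians, and $p_*$ and $\beta_p\ge0$ are fixed. The case $p_*=2$ is the Sherrington–Kirkpatrick (SK) model. At high temperature, Glauber dynamics samples $\mu$ in $O(n\log n)$ sequential steps [3]. We ask whether $\mu$ has an RNC sampler, meaning one with polylogarithmic depth, polynomial work and small total variation (TV) error.

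### Previous results

- Lee [12] obtained depth $\widetilde O(n^{1/2})$. Anari, Das and Haqi [2] improved this to $\widetilde O(n^{1/3})$. They reach polylogarithmic depth only in normalized Wasserstein distance, which allows errors on $o(n)$ spins.
- For quadratic $H$, Chen, Guo, Zhang and Zou [6] gave an RNC sampler when the interaction has spectral width below $1$. This covers the SK model at inverse temperature $\beta<1/4$.
- Feng, Hayes and Yin [8] and Liu and Yin [13] parallelize single-site dynamics itself, under Dobrushin-type bounds on *absolute* influences. For the SK model the influence matrix has norm of order $\sqrt n$, so these results do not give polylogarithmic depth at any fixed $\beta>0$.

### New results

Let $f=(f_1,\dots,f_n)$ be real polynomials of degree at most $D$, where $D\ge1$. They are given as lists of monomials, and $S$ denotes $n$ plus the total length of these lists. One step of the *$f$-dynamics* picks a uniform $i\in[n]$ and sets $x_i=\pm1$ with probability $(1\pm\tanh f_i(x))/2$. For multilinear $H$ and $f=\nabla H$, this is Glauber dynamics.

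For $B\ge1$, call $f$ *$B$-regular* if its Jacobian satisfies
$$\|f'(z)\|_{\rm op}\le B\qquad\text{for all }z\in\mathbb C^n\text{ with }|z|\le2\sqrt n .$$
For an Ising model, $f(x)=Jx+h$, this just says $\|J\|_{\rm op}\le B$.

We use a PRAM with real arithmetic. Elementary functions, the Gaussian distribution function $\Phi$ and its inverse, and draws from fixed one-dimensional laws have unit cost.

**Theorem 1.** Let $f$ be $B$-regular, $N\ge1$, $\varepsilon\in(0,\frac12]$ and $\eta\in(0,1]$. Put $L=2D\log(2nN/\varepsilon)$. From any initial state, the first $N$ updates of the $f$-dynamics can be sampled jointly, within TV distance $\varepsilon$, with
$$\text{depth }\ (1+N/n)\,B^2L^{O(1/\eta)}\qquad\text{and expected work }\ (1+N/n)\,S\,n^{\eta}L^{O(1/\eta)}.$$
If $D=1$, depth $(1+N/n)B^2L^{O(1)}$ and expected work $(1+N/n)\,S\,L^{O(1)}$ suffice.

No mixing assumption is made, and $B$ need not be small.

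**Corollary 2.** With probability $1-o(1)$ over the disorder, each measure below can be sampled within TV distance $\varepsilon$ in depth $\operatorname{polylog}(n/\varepsilon)$.

1. The model (1) with any field $h$, when $\sum_p\beta_p\sqrt{p^3\log p}\le A_0$, where $A_0$ is the absolute constant of [3]. The expected work is $n^{p_*+\eta}\operatorname{polylog}(n/\varepsilon)$ for any fixed $\eta>0$.
2. The zero-field SK model, with couplings of variance $\beta^2/n$, for every fixed $\beta<1/2$.
3. The SK model at any fixed $\beta$, in a sufficiently large constant uniform field.

In cases 2 and 3 the expected work is $n^2\operatorname{polylog}(n/\varepsilon)$.

Stopping when the work exceeds $1/\varepsilon$ times its expected bound makes the work polynomial in the worst case. Thus case 1 gives an RNC sampler in the regime studied in [2, 12]. We have not optimized the logarithmic exponents, which are large.

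### The idea

A related construction is the LocalMetropolis chain of Feng, Sun and Yin [9]. It proposes new values for all variables at once. Each constraint flips an auxiliary coin whose bias cancels that constraint's contribution to the Metropolis ratio. On a spin glass this chain almost never moves, because an SK spin must pass $n-1$ checks, each failing with probability of order $n^{-1/2}$.

Our chain also has simultaneous proposals and cancelling auxiliary variables, but these variables are Gaussian observations. One observation cancels the interaction and leaves a smaller one. After $O(\log n/\log\log n)$ observations, a product proposal is accepted with probability close to $1$ (Section 3). This extends the Hubbard–Stratonovich transform, as used in [5, 6, 7], beyond quadratic interactions.

The construction needs a very weak interaction. We therefore apply it to the law of a short stretch of the trajectory, which is weakly interacting even when the Gibbs measure is not (Section 4).

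## 2. Preliminaries

For complex vectors, $|z|$ is the Hermitian norm and $z\cdot z'=\sum_i z_iz_i'$ is bilinear. Matrix norms are operator norms. Throughout, $Q$ is an integer larger than a suitable absolute constant. We use five standard facts.

**(F1)** *Cauchy's estimate.* If a polynomial satisfies $|P|\le A$ on the complex ball of radius $\rho$ about $z$, then $|\nabla P(z)|\le A/\rho$ and $\|\nabla^2P(z)\|\le4A/\rho^2$.

**(F2)** A standard Gaussian $\xi\in\mathbb R^j$ has $\mathbb E\,e^{|\xi|^2/4}=2^{j/2}$. Hence $\Pr(|\xi|>t)\le2^{j/2}e^{-t^2/4}$.

**(F3)** Let $p$ be a density on $\mathbb R^j$ with $-\nabla^2\log p\succeq\alpha I$, where $\alpha>0$. Then $W_2(\rho,p)^2\le(2/\alpha)\,\mathrm{KL}(\rho\|p)$ for every law $\rho$ [14]. The mode $y_*$ of $p$ satisfies $|y_*|\le|\nabla\log p(0)|/\alpha$ and $\mathbb E_p|y-y_*|^2\le j/\alpha$.

**(F4)** *Matrix Chernoff bound* [17]. Let $X_t$ be independent positive semidefinite $j\times j$ matrices with $\|X_t\|\le b$ and $\|\sum_t\mathbb EX_t\|\le v$. Then $\|\sum_tX_t\|\le6v+bQ$, except with probability $j2^{-Q}$.

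**(F5)** *The logistic law is a Gaussian scale mixture* [4]. Let $K$ have the Kolmogorov law,
$$\Pr(K\le s)=\frac{\sqrt{2\pi}}s\sum_{j\ge1}e^{-(2j-1)^2\pi^2/(8s^2)}.$$
Then $\mathbb E\,\Phi(v/K)=(1+\tanh v)/2$ for all real $v$. The series gives $\Pr(K\le1/Q)\le e^{-Q}$.

## 3. Cancelling an interaction by Gaussian observations

Let $d\ge Q$, and set
$$T=Q^5,\qquad r=Q^4\sqrt d,\qquad R=Q^3r,\qquad M=r^2/T=Q^3d .$$
Let $k$ be the least power of two with $Q^k\ge M^2$, and assume $k\le Q$.

Let $\nu$ be a probability measure on $\mathbb R^d$ and $F$ a real polynomial of degree at most $2D$. Our target is a probability measure $\pi\propto e^F\nu$. Define
$$\nu_h(dw)\propto\exp\Big(h\cdot w-\frac{k-1}{2T}|w|^2\Big)\,\nu(dw),\qquad \mathcal W=\{w\in\mathbb R^d:|w|\le r/Q\}.$$
We make three assumptions.

- **(H1)** $|F(w)|\le M/Q$ for all complex $w$ with $|w|\le2R$.
- **(H2)** $\operatorname{Cov}(\nu_h)\preceq Q^3I$ for all $h\in\mathbb R^d$.
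- **(H3)** $\pi(\mathcal W^c)\le e^{-d}$, and $\nu_h(\mathcal W^c)\le e^{-d}$ whenever $|h|\le\sqrt d$.

### 3.1 The chain

Write $y=(y_1,\dots,y_{k-1})$ with $y_j\in\mathbb R^d$, and put $h(y)=T^{-1}\sum_jy_j$. We define polynomials $P_j$ and polynomial vector fields $u_j$ in the variables $w,y_1,\dots,y_{j-1}$. Gradients are taken in $w$. Start with $P_1=F$, and for $1\le j<k$ set
$$u_j(w)=\int_0^1(\nabla P_j)(sw)\,ds,$$
$$P_{j+1}=\begin{cases}y_j\cdot u_j-\dfrac T2\displaystyle\sum_{l=(j+1)/2}^{j}u_l\cdot u_l&\text{if $j+1$ is a power of two,}\\[2mm] y_j\cdot u_j&\text{otherwise.}\end{cases} \tag{2}$$
Collecting the quadratic terms only at powers of two will keep the depth small. Put $V(y)=\sum_{j<k}P_j(0,y)$.

One step of the chain, from state $w$, is as follows.

1. **Observe.** For $j=1,\dots,k-1$ in turn, draw $y_j\sim\mathcal N(w+Tu_j(w),\,TI)$.
2. **Propose.** Draw $w'\sim\nu_{h(y)}$.
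3. **Filter.** Move to $w'$ with probability $\min\{1,e^{P_k(w',y)-P_k(w,y)}\}$.

Let $q_w(y)$ be the density of the observations, and let $\gamma$ be the density of $\mathcal N(0,TI_d)$.

**Lemma 3.** For all real $w$ and $y$,
$$e^{F(w)}q_w(y)=e^{V(y)+P_k(w,y)}\prod_{j<k}\gamma(y_j-w). \tag{3}$$
Consequently $\pi$ is stationary for the chain.

*Proof.* We have $P_j(w)=P_j(0)+w\cdot u_j(w)$. Therefore
$$P_j(w)+\log\frac{\gamma(y_j-w-Tu_j)}{\gamma(y_j-w)}=P_j(0)+y_j\cdot u_j-\frac T2\,u_j\cdot u_j .$$
Sum over $j<k$. Since $k$ is a power of two, each term $u_l\cdot u_l$ occurs exactly once in (2). The right sides therefore sum to $V+P_2+\dots+P_k$. Cancelling $P_2,\dots,P_{k-1}$ gives (3).

If $w\sim\pi$, then by (3) the law of $w$ given $y$ is proportional to $e^{P_k(w,y)}\nu_{h(y)}(dw)$. Steps 2 and 3 form a Metropolis step for this law. ∎

**Lemma 4.** For complex $w,y$ with $|w|\le R$ and $|y|\le r$,
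$$T|u_j|\le rQ^{-j-2},\qquad|V|\le2M/Q,\qquad|P_k|\le1/M .$$

*Proof.* Let $R_j=(2-(j-1)/k)R$. We show by induction that $|P_j|\le MQ^{-j}$ when $|w|\le R_j$ and $|y|\le r$. The case $j=1$ is (H1).

Assume the claim up to $j$, and let $|w|\le R_{j+1}$. By (F1), $|u_l|\le kMQ^{-l}/R$ for $l\le j$. Using $TM=r^2$ and $kr/R\le Q^{-2}$, we obtain
$$T|u_l|\le rQ^{-l-2},\qquad|y_j\cdot u_j|\le MQ^{-j-2},\qquad T|u_l|^2\le MQ^{-2l-4}.$$
Every index in the sum in (2) has $2l\ge j+1$. Hence
$$|P_{j+1}|\le MQ^{-j-2}+MQ^{-j-5}\le MQ^{-j-1}.$$
Summing over $j$ bounds $V$. Finally, $MQ^{-k}\le1/M$. ∎

### 3.2 Mixing

We compare the chain with an ideal two-block sampler. The next lemma uses only (H2), (H3) and $2\le k\le Q$.

**Lemma 5.** Let $U(y)$ be smooth, with $\|\nabla^2U\|\le1/(4T)$ everywhere and $|\nabla U(0)|\le r/(2T)$. Let
$$\Pi(dw,dy)\propto e^{U(y)}\prod_{j<k}\gamma(y_j-w)\;\nu(dw)\,dy .$$
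Start from any $y$ with $|y|\le r/4$, and alternately resample $w$ and $y$ from their conditional laws under $\Pi$. After the $j$-th update of $w$, its KL divergence from the marginal $\Pi_w$ is at most $M(2/Q)^{j-1}$.

*Proof.* Given $y$, the law of $w$ is $\nu_{h(y)}$. Let $\Lambda(h)$ be the logarithm of the normalizing constant of $\nu_h$. By (H2), $0\preceq\nabla^2\Lambda\preceq Q^3I$. The $y$-marginal of $\Pi$ is
$$p(y)\propto\exp\big(U(y)+\Lambda(h(y))-|y|^2/(2T)\big).$$
The Hessian of $\Lambda(h(y))$ has norm at most $Q^3k/T^2\le1/(QT)$. So $-\nabla^2\log p\succeq I/(2T)$. The KL divergence between two tilts is a Bregman divergence of $\Lambda$, so also
$$\mathrm{KL}(\nu_{h(y)}\|\nu_{h(y')})\le\frac{|y-y'|^2}{2QT}.$$

Suppose $y$ has law $\rho$, and the next $w$ has law $\rho'$. Couple $\rho$ and $p$ optimally. Joint convexity of KL and (F3) give
$$\mathrm{KL}(\rho'\|\Pi_w)\le\frac{W_2(\rho,p)^2}{2QT}\le\frac2Q\,\mathrm{KL}(\rho\|p). \tag{4}$$
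The step from $w$ to $y$ does not increase KL divergence.

It remains to bound the first update. By (H2), (H3) and Chebyshev's inequality, the mean of $\nu_0$ has norm at most $r/Q+\sqrt{2Q^3d}\le2r/Q$. Hence $|\nabla\log p(0)|\le r/T$. By (F3), $|y_*|\le2r$ and $\mathbb E_p|y-y_*|^2\le2Tkd\le r^2$. The initial point mass is therefore within $W_2$-distance $4r$ of $p$. The first inequality in (4) now gives divergence at most $M$. ∎

**Proposition 6.** Started in $\mathcal W$, the chain of Section 3.1 is within TV distance $2^{1-Q}$ of $\pi$ after $Q\lceil\log M\rceil$ steps.

*Proof.* Fix $w\in\mathcal W$.

*The chain rarely leaves $\mathcal W$.* Write $y_j=w+Tu_j+\sqrt T\,\xi_j$. By (F2), $|\xi|\le3\sqrt{kd}$ except with probability $e^{-d}$. On this event, Lemma 4 and induction on $j$ give
$$|(y_1,\dots,y_j)|\le\sqrt k\,\frac rQ+3\sqrt{Tkd}+r\sum_{l\ge1}Q^{-l-2}\le\frac r4 .$$
Then $|h(y)|\le\sqrt k\,r/T\le\sqrt d$. By (H3), the proposal lies in $\mathcal W$ except with probability $e^{-d}$. When it does, Lemma 4 shows that it is accepted with probability at least $e^{-2/M}$.

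*One step is close to an ideal step.* Take a smooth radial cutoff $\chi$ with values in $[0,1]$, equal to $1$ for $|y|\le r/4$ and to $0$ for $|y|\ge r/2$. Choose it with $|\nabla\chi|=O(1/r)$ and $\|\nabla^2\chi\|=O(1/r^2)$. Put $U=\chi V$. By Lemma 4 and (F1),
$$|U|\le\frac{2M}Q,\qquad|\nabla U(0)|\le\frac{2r}{QT},\qquad\|\nabla^2U\|=O\Big(\frac M{Qr^2}\Big)=O\Big(\frac1{QT}\Big).$$
So Lemma 5 applies.

The ideal law of $y$ given $w$ is proportional to
$$\tilde q_w(y)=e^{U(y)-F(w)}\prod_{j<k}\gamma(y_j-w).$$
On $\{|y|\le r/4\}$, identity (3) gives $|\log(\tilde q_w/q_w)|\le1/M$. Outside this ball, $q_w$ has mass at most $e^{-d}$, and $\tilde q_w$ has mass at most
$$e^{3M/Q}\Pr\big(\sqrt T|\xi|>r/8\big)\le e^{3M/Q}\,2^{kd/2}e^{-M/256}\le e^{-d}.$$
Since $M\le d^4$, we have $e^{-d}\le1/M$. Thus an actual step and an ideal step from $w$ can be coupled so that, except with probability $O(1/M)$, they agree, have $|y|\le r/4$, and end in $\mathcal W$.

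*Amplification.* Let $s=\lceil\log M\rceil$. By Lemma 5 and Pinsker's inequality, $s$ actual steps from any point of $\mathcal W$ give a law within $1/8+O(s/M)\le1/4$ of $\Pi_w$. So two copies started in $\mathcal W$ can be coupled to agree after $s$ steps with probability at least $1/2$.

Apply this coupling in $Q$ consecutive blocks to our chain and a stationary copy. The probability that either copy is ever outside $\mathcal W$ is $O(Qs\,e^{-d})\le2^{-Q}$. The probability that both stay in $\mathcal W$ and all $Q$ attempts fail is at most $2^{-Q}$. ∎

### 3.3 Cost of a step

**Lemma 7.** One step uses one sample from some $\nu_h$ and at most $(12k^3D^2)^k$ evaluations of $\nabla F$, arranged in at most $k^2$ parallel rounds. The other operations take depth $(k\log(Dd))^{O(1)}$ and work $O\big(d\,(12k^3D^2)^k\big)$.

*Proof.* In (2), the degree in $w$ can grow only at powers of two, where it at most doubles. So every $P_j$ has degree at most $\Delta=2Dk$ in $w$.

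By univariate interpolation, $u_j(w)$ is a fixed linear combination of $\Delta$ values of $\nabla P_j$. Likewise, a directional derivative $u_j'(w)v$ is a fixed linear combination of $\Delta$ values of $u_j$ on the line $w+\mathbb Rv$.

The Jacobian $u_j'(w)=\int_0^1s\,(\nabla^2P_j)(sw)\,ds$ is symmetric. Hence
$$\nabla P_{j+1}=u_j'\,y_j-T\sum_lu_l'\,u_l ,$$
where the sum is present only when $j+1$ is a power of two. One evaluation of $\nabla P_{j+1}$ thus needs at most $3k\Delta^2$ evaluations of gradients $\nabla P_l$ with $l\le j$. They form one parallel batch, except at powers of two. There they form two batches, because $u_l$ is needed before $u_l'u_l$.

Unrolling the recursion, $\nabla P_j$ needs at most $(3k\Delta^2)^{j-1}$ evaluations of $\nabla F$, in at most $2^{\lfloor\log_2j\rfloor}\le k$ rounds. A step computes $u_1(w),\dots,u_{k-1}(w)$ in sequence, and then all $u_j(w')$ in parallel. These determine both values of $P_k$, and the bounds follow. ∎

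## 4. One window of the dynamics

Assume $Q\ge C\log(2n)$ for a large absolute constant $C$. Set
$$m=\Big\lfloor\frac n{B^2Q^{50}}\Big\rfloor,\qquad\theta=\frac mn,\qquad\tau=Q^{-17},\qquad d=2m,$$
and suppose $m\ge Q$. The parameter $k$ of Section 3 then satisfies
$$k\le12+4\,\frac{\log n}{\log Q}\le Q. \tag{5}$$

Fix any state $x\in\{\pm1\}^n$. Draw the next $m$ sites $i_1,\dots,i_m$ independently and uniformly. Let $z_t\in\{-2,0,2\}$ denote the change of spin at step $t$.

Let $E$ be the $n\times m$ matrix whose $t$-th column is the basis vector $e_{i_t}$. Let $z_{<t}$ be $z$ with coordinates $t,\dots,m$ set to zero. The field at step $t$ is then $f_{i_t}(x+Ez_{<t})$.

Put $J=f'(x)$. Call steps $s<t$ *linked* if $i_s=i_t$ or $|J_{i_ti_s}|>\tau$. Call the connected components of this graph on $[m]$ *clusters*. Define $\ell_t$ and $a_t$ by
$$\ell_t(z)=f_{i_t}(x)+\sum_{s<t\text{ linked to }t}J_{i_ti_s}z_s,\qquad f_{i_t}(x+Ez_{<t})=\ell_t(z)+\frac{a_t(z)}Q. \tag{6}$$
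Both depend only on $z_{<t}$. Moreover, $\ell_t$ depends only on the cluster of $t$.

### 4.1 The interaction between clusters is weak

The proof of the next lemma uses the classical dyadic decomposition of a triangular matrix [11] and a random-submatrix estimate in the style of [16].

**Lemma 8.** The cluster $\mathcal C(t)$ of each step $t$ satisfies $\mathbb E\,2^{|\mathcal C(t)|}=O(1)$. Except with probability $O(n^22^{-Q})$, all clusters have size at most $Q$, and
$$|a(z)|\le Q^{-13}|z|\qquad\text{for all }z\in\mathbb C^m\text{ with }|z|\le Q^8\sqrt m. \tag{7}$$

*Proof.* **Clusters.** Every row and column of $J$ has Euclidean norm at most $B$. Given one site, at most $1+2B^2/\tau^2$ choices of a second site can create a link. So a fixed tree on $j$ steps is present with probability at most $\lambda^{j-1}$, where $\lambda=3B^2/(\tau^2n)$. Note that $m\lambda\le3Q^{-16}$. By Cayley's formula,
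$$\Pr(|\mathcal C(t)|\ge j)\le\binom{m-1}{j-1}j^{j-2}\lambda^{j-1}\le(em\lambda)^{j-1}\le4^{1-j}.$$
This proves both claims about clusters. When all clusters have size at most $Q$, each site occurs at most $Q$ times, so $\|E\|^2\le Q$.

**Decomposition.** Obtain $J^\circ$ from $J$ by setting the diagonal, and all entries of modulus above $\tau$, to zero. Put
$$A_{ts}=J^\circ_{i_ti_s}\mathbf 1_{s<t},\qquad\Psi(v)=f(x+v)-f(x)-Jv,\qquad b_t(z)=\Psi_{i_t}(Ez_{<t}).$$
Then $a(z)/Q=Az+b(z)$.

Bisect $[m]$ recursively, writing $I^-$ and $I^+$ for the left and right halves of an interval $I$. There are at most $Q$ levels. For each $t$, the set $\{1,\dots,t-1\}$ is the disjoint union of the intervals $I^-$ for which $t\in I^+$.

**Linear part.** The absolute row and column sums of $J-J^\circ$ are at most $B+B^2/\tau$. Hence $\|J^\circ\|\le3B^2/\tau$.

Fix $I$, and let $Y$ be the matrix with rows $J^\circ_{i_t,\cdot}$ for $t\in I^+$. Apply (F4) to the outer products of these rows, and to the squared entries of each column. This gives
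$$\|Y\|^2\le6\theta\|J^\circ\|^2+B^2Q,\qquad\max_j|Ye_j|^2\le6\theta B^2+\tau^2Q .$$
The block $A_{I^+,I^-}$ has columns $Ye_{i_s}$ for $s\in I^-$, and these indices are independent of $Y$. A further application of (F4) gives
$$\|A_{I^+,I^-}\|^2\le6\theta\|Y\|^2+Q\max_j|Ye_j|^2\le\frac{324\,\theta^2B^4}{\tau^2}+12\,\theta B^2Q+\tau^2Q^2\le4\tau^2Q^2 .$$
These bounds hold for all $I$ except with probability $O(n^22^{-Q})$. Blocks on one level occupy disjoint rows and columns. Summing over levels gives $\|A\|\le2\tau Q^2=2Q^{-15}$.

**Nonlinear part.** We have $\Psi'(0)=0$, and $\|\Psi'(v)\|\le2B$ for complex $|v|\le\sqrt n$. By the Schwarz lemma, $\|\Psi'(v)\|\le2B|v|/\sqrt n$ there.

For $z$ as in (7), all points $Ez_{<t}$ lie in the ball of radius $Q^{8.5}\sqrt m$. On that ball,
$$\|\Psi'\|\le2BQ^{8.5}\sqrt\theta\le\zeta:=2Q^{-16.5}.$$
Set $v_I=\Psi(Ez_{<\min I^+})-\Psi(Ez_{<\min I^-})$. Then $|v_I|\le\zeta\sqrt Q\,|z_{I^-}|$, and by telescoping
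$$b_t(z)=\sum_{I:\,t\in I^+}(v_I)_{i_t}.$$
The contribution of one level to $b(z)$ has squared norm at most $\sum_IQ|v_I|^2\le Q^2\zeta^2|z|^2$. Summing over levels gives $|b(z)|\le Q^2\zeta|z|=2Q^{-14.5}|z|$.

Adding the two parts and multiplying by $Q$ proves (7). ∎

### 4.2 The law of the window

We now add a Gaussian variable to each update, as in data augmentation for binary regression [1, 10].

Draw independent Kolmogorov variables $K_1,\dots,K_m$, and condition on them and on the sites. Assume that the events of Lemma 8 hold and that all $K_t>1/Q$. Put $c_t=(K_t^2-Q^{-2})^{1/2}$.

Let $\sigma_t\in\{\pm1\}$ be the new spin at step $t$. By (F5), an update with field $v$ may be realized by giving $\sigma_t$ the probability
$$\Phi\Big(\frac{\sigma_tv}{K_t}\Big)=\mathbb E\,\Phi\Big(\frac{\sigma_t(v+\xi_t/Q)}{c_t}\Big),$$
where $\xi_t$ is a fresh standard Gaussian. On the right, replace $\Phi$ by
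$$\psi=e^{-Q}+(1-2e^{-Q})\Phi .$$
This changes the law of the window by at most $me^{-Q}$ in TV.

Put $g_t=\xi_t+a_t(z)$, and let $\varphi$ be the standard Gaussian density. By (6), the vector $w=(z,g)\in\mathbb R^d$ has law
$$\pi(z,dg)=\prod_{t=1}^m\varphi\big(g_t-a_t(z)\big)\,\psi\Big(\frac{\sigma_t(\ell_t(z)+g_t/Q)}{c_t}\Big)\,dg_t .$$
Here $z$ ranges over the $2^m$ possible sequences of changes, and $z$ determines $\sigma$.

Define the probability measure $\nu$ by the same formula with $a=0$. Steps at the same site are linked, so **$\nu$ is a product over clusters**. Moreover,
$$\pi=e^F\nu,\qquad F(z,g)=g\cdot a(z)-\tfrac12\,a(z)\cdot a(z), \tag{8}$$
and $F$ is a polynomial of degree at most $2D$.

**Lemma 9.** These $\pi,\nu,F$ satisfy (H1)–(H3), for any $2\le k\le Q$. Each $\nu_h$ can be sampled in depth $Q^{O(1)}$ and work $Q^{O(1)}\sum_t2^{|\mathcal C(t)|}$.

*Proof.* Since $2R\le Q^8\sqrt m$, (7) gives, for complex $|w|\le2R$,
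$$|F(w)|\le2Q^{-13}|w|^2\le8Qd\le M/Q. \tag{9}$$
This is (H1).

The measure $\nu_h$ is again a product over clusters. Given $z$, the $g_t$ are independent. The density of $g_t$ is proportional to a Gaussian density times a weight in $[e^{-Q},1]$. That Gaussian has variance at most $1$. Its mean $\bar g_t$ does not depend on $z$, and $|\bar g|\le|h|$. Therefore
$$\mathbb E\big[e^{(g_t-\bar g_t)^2/4}\mid z\big]\le\sqrt2\,e^Q. \tag{10}$$
By Jensen's inequality, $\operatorname{Var}g_t\le4Q+2$. Also $\operatorname{Var}z_t\le4$. So the covariance matrix is block diagonal, and each block has trace at most $Q(4Q+6)\le Q^3$. This is (H2).

Multiplying (10) over $t$ and applying Markov's inequality gives $|g-\bar g|\le Q^2\sqrt d$, except with probability $e^{-d}$. Since $|z|\le2\sqrt m$ and $r/Q=Q^3\sqrt d$, this proves (H3) for $\nu_h$. For $\pi$, it follows from $g=\xi+a(z)$, (7) and (F2).

To sample $\nu_h$, treat all clusters in parallel. In a cluster $\mathcal C$, list the $2^{|\mathcal C|}$ possible values of $z_{\mathcal C}$. Their weights are explicit, because
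$$\mathbb E\,\Phi(\alpha+\beta\xi)=\Phi\big(\alpha/\sqrt{1+\beta^2}\big)$$
for a standard Gaussian $\xi$. Choose $z_{\mathcal C}$ by prefix sums. The conditional law of $g_t$ is then an explicit mixture of two laws. One is Gaussian, and the other is a coordinate of a planar Gaussian conditioned on a half-plane. Both can be sampled in constant time using $\Phi^{-1}$. ∎

## 5. Proof of Theorem 1

Take $Q=\lceil(CL)^{12/\eta}\rceil$ for a large absolute constant $C$.

If $m<Q$, then $n\le B^2Q^{51}$, and performing the $N$ updates one at a time meets the stated bounds. Otherwise, simulate $\lceil N/m\rceil$ consecutive windows as follows, and discard any surplus updates.

1. Draw the sites and the $K_t$. Compute the required rows of $J$ and the clusters.
2. If some cluster has size above $Q$, or some $K_t\le1/Q$, return $z=0$.
3. Otherwise run the chain of Section 3.1 for the measure (8), from $w=0$, for $Q\lceil\log M\rceil$ steps. Return the $z$-part of the final state.

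**Accuracy.** Combine Lemmas 8 and 9, Proposition 6, (F5), and the error from replacing $\Phi$ by $\psi$. From every starting state, one window has TV error $O(n^22^{-Q})$. Coupling the windows one after another gives total error $O(Nn^22^{-Q})\le\varepsilon$.

**Cost.** Let $S_i$ be $1$ plus the length of $f_i$. By (8),
$$\nabla_gF=a(z),\qquad\nabla_zF=\sum_t\big(g_t-a_t(z)\big)\nabla a_t(z).$$
Each site occurs at most $Q$ times in the window, which we check first by sorting. So (6) lets us evaluate $\nabla F$ in depth $Q^{O(1)}$ and work $Q^{O(1)}\sum_tS_{i_t}$. Step 1 obeys the same bounds, using a parallel connectivity algorithm.

Since $k=O(\log n)$, we have $12k^3D^2\le(CL)^3\le Q^{\eta/4}$. By (5),
$$(12k^3D^2)^k\le Q^{3\eta}\,n^\eta .$$
By Lemmas 7–9, a window therefore takes depth $Q^{O(1)}$ and expected work $Q^{O(1)}n^\eta\,mS/n$. There are at most $1+2B^2Q^{50}N/n$ windows. This proves the general statement.

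**The case $D=1$.** Now take $Q=\lceil CL\rceil$. The map $a$ is linear, so $F(w)=\frac12\,w\cdot\Gamma w$ for a symmetric matrix $\Gamma$. By (9), $\|\Gamma\|\le4Q^{-13}$.

Here a single classical Hubbard–Stratonovich observation cancels $F$ exactly. Set $k=2$ and $\Sigma=I+T\Gamma$, so that $\|\Sigma-I\|\le4Q^{-8}$. Given $w$, draw $y\sim\mathcal N(\Sigma w,T\Sigma)$. Expanding the square shows that $e^{F(w)}$ times this density is a constant multiple of
$$e^{U(y)}\gamma(y-w),\qquad\text{where}\qquad U(y)=\frac{y\cdot(I-\Sigma^{-1})y}{2T}.$$
Thus Lemma 5 applies, and $\Pi_w=\pi$. Starting from $y=0$, after $Q$ updates of $w$ the TV error is at most $2^{-Q}$.

To draw $y$, replace $\Sigma^{1/2}$ by the first $Q$ terms of its binomial series. The operator-norm error is at most $Q^{-Q}$, which costs $O(\sqrt d\,Q^{-Q})$ in TV per draw. A window now needs only $O(Q^2)$ evaluations of $\nabla F(w)=\Gamma w$ and $Q$ samples from measures $\nu_h$. This gives the stated bounds. ∎

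## 6. Proof of Corollary 2

**Regularity.** Extend the order-$p$ tensor $G$ in (1) by zeros on tuples with a repeated index. For fixed real unit vectors, $G(v_1,\dots,v_p)$ is a centred Gaussian of variance at most $1$. Take a $1/(2p)$-net of the unit sphere in each argument, of size at most $(1+4p)^n$. A union bound gives, except with probability $e^{-n}$,
$$|G(v_1,\dots,v_p)|\le C_p\sqrt n\,\prod_j|v_j|\qquad\text{for all real }v_1,\dots,v_p .$$
Splitting into real and imaginary parts extends this to complex vectors, at the cost of a factor $2^{p/2}$.

So for $|z|\le2\sqrt n$, the degree-$p$ part of $H$ has Hessian norm at most
$$\beta_p\,p^2\,2^{p/2}C_p\,n^{-(p-1)/2}\sqrt n\,(2\sqrt n)^{p-2}=O(1).$$
Thus $\nabla H$ is $O(1)$-regular, at every fixed temperature and for every $h$. The same tensor bound gives $|H(x)-h\cdot x|=O(n)$ on the cube. Also $S=O(n^{p_*})$.

**Case 1.** Under the stated condition, Anari, Jain, Koehler, Pham and Vuong [3] prove approximate tensorization of entropy with constant $O(1)$, with probability $1-e^{-\Omega(n)}$. Each Glauber step therefore contracts the KL divergence from $\mu$ by a factor $1-\Omega(1/n)$.

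Start from the product measure proportional to $e^{h\cdot x}$, whose divergence from $\mu$ is $O(n)$. Then $N=O(n\log(n/\varepsilon))$ steps reach TV distance $\varepsilon/2$. Apply Theorem 1 with error $\varepsilon/2$.

**Cases 2 and 3.** With probability $1-o(1)$, Glauber dynamics has mixing time $O(n\log n)$. This is proved in [18] for $\beta<1/2$. Paliy and Sohn [15] prove it for every fixed $\beta$ and every fixed uniform field of strength at least $C(1+\beta\sqrt{\log(1+\beta)})$. Apply the case $D=1$ of Theorem 1 with $N=O(n\log n\,\log(2/\varepsilon))$. ∎
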